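# Small balls determine posterior contraction for every log-concave prior

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a log-concave probability measure on a separable Banach space gives mass $e^{-p}$ to one ball of radius $\varepsilon$, then all but $e^{-p}$ of its mass lies in $e^{28p}$ balls of radius $C\varepsilon$, where $C$ is universal. This extends the contraction theorem of van der Vaart and van Zanten from Gaussian priors to all log-concave priors. When the norm is equivalent to the statistical distance, we also find the exact rate, with matching upper and lower bounds. The main step is a proof of the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris.

## 1. Introduction and results

Let $\Pi$ be a Borel probability measure on a separable Banach space. Let $\|\cdot\|$ be a continuous seminorm, with closed balls $B(w,r)$. The measure is *log-concave* if
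$$\Pi(sA+(1-s)A')\ge \Pi(A)^s\,\Pi(A')^{1-s}$$
for all compact $A,A'$ and $0<s<1$.

The class contains Gaussian, Laplace, Besov and uniform series priors. It is closed under products, continuous linear maps and conditioning on closed convex sets [3]. It therefore also contains the versions of these priors constrained to be bounded, monotone or convex.

### Previous results

Van der Vaart and van Zanten [18] showed that, for centred Gaussian priors, the prior mass condition
$$\Pi(B(w_0,\bar\varepsilon_n))\ge e^{-n\bar\varepsilon_n^2}\tag{1}$$
by itself gives posterior contraction at rate $\bar\varepsilon_n$. Their key point is that (1) produces a set of small metric entropy carrying almost all the prior mass. The proof uses Gaussian isoperimetry and the Cameron–Martin formula, as does the Kuelbs–Li theorem [10]. Castillo [4] gave lower bounds for Gaussian priors, which match in important examples. In general, (1) does not give the exact rate.

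Agapiou, Dashti and Helin [1] extended [18] to products of densities proportional to $e^{-|x|^q/q}$, $1\le q\le2$. Their entropy bound is weaker than the Gaussian one, and this costs them the minimax rate in density estimation.

The geometric obstacle is the following. For a symmetric log-concave vector $X\sim\mu$ in $\mathbb R^d$, the *centroid body* $Z_p(\mu)$ is the convex body with support function $\theta\mapsto\|\theta\cdot X\|_{L_p}$. It plays the role of the RKHS ball of radius $\sqrt p$. The *generalized dual Sudakov conjecture* [14] asserts that, for every symmetric convex body $K$, the body $Z_p(\mu)$ is covered by $e^{Cp}$ translates of $C(\mathbb E\|X\|_K)K$. In [14] this is proved for ellipsoids, for $p\ge d$, and for cubes up to logarithmic factors in $d$.

### New results

**Theorem 1 (one ball controls the entropy).** There is a universal constant $C_0$ with the following property. Let $\Pi$ be log-concave, $p\ge1$, and $\Pi(B(w_0,\varepsilon))\ge e^{-p}$ for some $w_0$ and $\varepsilon>0$. Then some union of at most $e^{28p}$ balls of radius $C_0\varepsilon$ has $\Pi$-measure at least $1-e^{-p}$.

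No symmetry, independence or regularity of the small ball function is assumed. The converse holds up to constants, by the pigeonhole principle.

**Theorem 2 (dual Sudakov inequality).** There is a universal constant $R$ with the following property. Let $\mu$ be a symmetric log-concave probability measure with a density on $\mathbb R^d$. Let $p\ge1$, and let $K$ be a symmetric convex body with $\mu(K)\ge e^{-p}$. Then
$$\mu(x+2RK)\ge e^{-13p}\qquad\text{for all }x\in\tfrac18Z_p(\mu).$$
Consequently, $Z_p(\mu)$ is covered by at most $e^{13p}$ translates of $32RK$.

Markov's inequality gives $\mu(2(\mathbb E\|X\|_K)K)\ge1/2$, so Theorem 2 proves the conjecture of [14]. It is stronger, since $K$ need only have measure $e^{-p}$.

For the statistical result, let $(P_w:w\in\Theta)$ have jointly measurable densities $f_w$, where $\Theta$ is a Borel set with $\Pi(\Theta)=1$. The data $X$ are drawn from $P_{w_0}$. We use the standard conditions of [8], with positive constants $a,b,\xi$ and sample size $n$.

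* **(K)** For $w\in\Theta$, the mean and the variance of $\log(f_{w_0}/f_w)$ under $P_{w_0}$ are at most $bn\|w-w_0\|^2$.
* **(T)** For $w_1\in\Theta$, there is a test of $w_0$ against $\Theta\cap B(w_1,\xi\|w_1-w_0\|)$ with both error probabilities at most $e^{-an\|w_1-w_0\|^2}$.

**Theorem 3 (the exact rate).** Assume (K) and (T). Let $\Pi$ be log-concave, with $\Pi(B(w_0,r))$ positive for all $r>0$ and not identically $1$. Then the equation
$$\Pi(B(w_0,2\varepsilon_n))=e^{n\varepsilon_n^2}\,\Pi(B(w_0,\varepsilon_n))\tag{2}$$
has a unique solution $\varepsilon_n>0$. For positive constants $\delta,M,C$ depending only on $a,b,\xi$,
$$\mathbb E_{w_0}\Pi(\|w-w_0\|>r\mid X)\le \frac{C}{nr^2}\qquad(r\ge M\varepsilon_n),$$
$$\mathbb E_{w_0}\Pi(\|w-w_0\|\le\delta\varepsilon_n\mid X)\le\frac{C}{n\varepsilon_n^2}.$$

So whenever $n\varepsilon_n^2\to\infty$, the posterior concentrates on the shell $\delta\varepsilon_n<\|w-w_0\|\le M\varepsilon_n$. The bounds are nonasymptotic, and the prior, norm and truth may depend on $n$.

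The rate (2) is never slower than (1), and it can be faster even for Gaussian priors. For $N(0,I_D)$ and $w_0=0$, it gives $\varepsilon_n^2\asymp D/n$, whereas (1) gives $(D\log n)/n$.

Conditions (K) and (T) hold for every prior in the white noise model, with the $L_2$ norm. They also hold for every prior in fixed-design Gaussian regression with known variance, with the empirical norm [8].

In log-density estimation and logistic classification they hold when $\Theta$ is uniformly bounded. The seminorms are, respectively, the standard deviation under the base probability measure and the $L_2$ norm of the design. On such a set these are equivalent to the Hellinger distance, so the Le Cam–Birgé tests apply. For unbounded priors in these two models, we obtain the same upper bound as [18].

**Corollary 4.** Let $\Pi$ be log-concave with $w_0$ in its support. Suppose (1) holds, with $\bar\varepsilon_n\to0$ and $n\bar\varepsilon_n^2\to\infty$. Then the posterior contracts at rate $\bar\varepsilon_n$ in each of the following settings.

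1. Density estimation with densities $e^w/\int e^w$, with (1) in the uniform norm and Hellinger loss.
2. Logistic classification with design law $G$, with (1) in $L_2(G)$ and $L_2(G)$ loss for the regression function.
3. White noise, and fixed-design Gaussian regression with known variance, in the norms above.

### Method

To prove Theorem 2, we push $\mu$ out in a given direction and look for a heavy translate of $K$ there. The pushed measure is not symmetric, but the difference of two independent samples from it is. The (B)-inequality, applied to this difference, yields a heavy translate of $RK+Z_p/64$. A self-bounding argument then removes the term $Z_p/64$.

We use two recent advances: Zhang's resampling argument for weak and strong moments [19], and the (B)-inequality, which follows from [15, 16]. Since [15] and [19] are preprints, we prove what we need from both. We do not address the primal Sudakov conjecture of Latała [11].

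## 2. Tools

In Sections 2–4, $X\sim\mu$ is symmetric and log-concave with a density on $\mathbb R^d$, and $p\ge1$. Write $Z=Z_p(\mu)$, with support function $h_Z$. Relative entropy is denoted by $D(\cdot\|\cdot)$ and mutual information by $I(\cdot\,;\cdot)$.

**Moments.** By [12, Proposition 3.8] (see also [14, Section 2]),
$$\|\theta\cdot X\|_{L_q}\le (q/p)\|\theta\cdot X\|_{L_p}\qquad(q\ge p\ge1).\tag{3}$$
The Paley–Zygmund inequality for $|\theta\cdot X|^p$ and symmetry give
$$\mu\{x:\theta\cdot x\ge h_Z(\theta)/2\}\ge\tfrac12(1-2^{-p})^2\,4^{-p}\ge e^{-4p}.\tag{4}$$
If $h_Z(\theta)\le1$, expanding the exponential and using $k!\ge(k/e)^k$ gives
$$\mathbb E\exp\Big(\frac{p}{2e}\,\theta\cdot X\Big)\le e^{p/(2e)}+\sum_{k>p}2^{-k}\le e^p.\tag{5}$$

**Displacement convexity** [13]. Let $\alpha,\beta$ be probability measures with bounded densities relative to $\mu$. Then there is a coupling $Y\sim\alpha$, $Y'\sim\beta$ such that
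$$D\big(\mathrm{law}(\tfrac{Y+Y'}2)\,\|\,\mu\big)\le\tfrac12D(\alpha\|\mu)+\tfrac12D(\beta\|\mu).\tag{6}$$

**The (B)-inequality.** Let $\rho$ be a symmetric log-concave probability measure with a density, and let $L$ be a symmetric convex body. Then
$$t\mapsto\log\rho(e^tL)\quad\text{is concave.}\tag{B}$$
This follows from the logarithmic Brunn–Minkowski inequality [15] by a theorem of Saroglou [16]. A proof is given in the Appendix.

## 3. A substitute for Borell's inequality

**Lemma 5.** If $K$ is a symmetric convex body with $\mu(K)\ge e^{-p}$, then $\mu(124(K+Z))\ge1-e^{-p}$.

The proof is Zhang's argument [19], with $\mu(\cdot\mid K)$ as the comparison measure.

*Proof.* Let $\nu\le e^p\mu$ be a probability measure and let $\nu'=\mu(\cdot\mid K)$. Both have relative entropy at most $p$ with respect to $\mu$. Fix a finite subset $\mathcal T$ of the polar body $(K+Z)^\circ$. Each $t\in\mathcal T$ satisfies $h_Z(t)\le1$ and $|t\cdot x|\le1$ on $K$. We claim that
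$$\int\max_{t\in\mathcal T}t\cdot x\,d\nu(x)\le124.\tag{7}$$

Let $\pi$ be the law under $\nu$ of a maximizing $t$. For $i\ge0$, put
$$W(i)=\sup\{\mathbb E\,T\cdot Y:\ T\sim\pi,\ Y\sim\nu,\ I(T;Y)\le i\}.$$
Define $W'$ in the same way with $\nu'$ in place of $\nu$. Both functions are nondecreasing, and $|W'|\le1$. For $i\ge\log|\mathcal T|$, the value $W(i)$ is the left side of (7). We use the chain rule
$$\mathbb E\,D(\mathrm{law}(Y\mid T)\,\|\,\mu)=I(T;Y)+D(\mathrm{law}(Y)\,\|\,\mu).\tag{8}$$

Take pairs $(T,Y)$ and $(T,Y')$ admissible for $W(i)$ and $W'(i')$. Given $T$, couple $Y$ and $Y'$ as in (6), and let $H=(Y+Y')/2$. By (8),
$$I(T;H)\le j:=p+(i+i')/2.$$
Draw $\widehat T$ from the conditional law of $T$ given $H$, independently of $(T,Y,Y')$ given $H$. Then $(\widehat T,H)$ has the same law as $(T,H)$, so
$$\mathbb E\,T\cdot Y+\mathbb E\,T\cdot Y'=\mathbb E\,\widehat T\cdot Y+\mathbb E\,\widehat T\cdot Y'.$$
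By data processing, both $I(\widehat T;Y)$ and $I(\widehat T;Y')$ are at most $j$. Hence
$$W(i)+W'(i')\le W(j)+W'(j).$$

Set $i_k=20p(4/3)^k$. For $k\ge0$ we have $p+(i_{k+1}+i_{k-2})/2=p+\frac{91}{96}i_k\le i_k$. Therefore
$$W(i_{k+1})-W(i_k)\le W'(i_k)-W'(i_{k-2}).$$
Summing over $k\ge0$ bounds the left side of (7) by $W(20p)+4$. The Gibbs variational inequality, with (5) and (8), gives $\frac p{2e}W(20p)\le 21p+p$. Thus $W(20p)\le44e<120$, which proves (7).

Let $\mathcal T$ increase to a dense subset of $(K+Z)^\circ$. This gives $\int\|x\|_{K+Z}\,d\nu\le124$. If the set $\{\|x\|_{K+Z}>124\}$ had $\mu$-measure at least $e^{-p}$, conditioning $\mu$ on it would contradict this bound. ∎

## 4. Proof of Theorem 2

Put $\eta=192000^{-28}$ and $R=3000/\eta$. Assume that $\mu(K)\ge e^{-p}$.

**Lemma 6.** For each $\theta\ne0$ there is a point $x$ with
$$\theta\cdot x\ge\tfrac14h_Z(\theta),\qquad \mu\big(x+RK+\tfrac1{64}Z\big)\ge e^{-6p}.$$

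*Proof.* Let $m=h_Z(\theta)/2$. Define a log-concave probability measure by
$$d\nu(x)\ \propto\ \exp\big(-12p\,(1-\theta\cdot x/m)_+\big)\,d\mu(x).$$
By (4), the normalizing constant lies in $[e^{-4p},1]$. Hence
$$\nu\le e^{4p}\mu,\qquad \nu\{\theta\cdot x<m/2\}\le e^{-2p}.\tag{9}$$
Half of the $\mu$-mass of $K$ lies in $\{\theta\cdot x\ge0\}$, so $\nu(K)\ge\frac12e^{-13p}\ge e^{-14p}$.

Apply Lemma 5 with $6p$ in place of $p$. Since $Z_{6p}(\mu)\subset6Z$ by (3), it gives $\mu(750(K+Z))\ge1-e^{-6p}$. By (9),
$$\nu(750(K+Z))\ge1-e^{-2p}.$$

Let $\rho$ be the law of the difference of two independent samples from $\nu$. It is symmetric and log-concave. For $L=2K+2\eta Z$, the two bounds just proved give
$$\rho(L)\ge\nu(K)^2\ge e^{-28p},\qquad \rho\big(\tfrac{750}\eta L\big)\ge(1-e^{-2p})^2\ge\tfrac12.$$
Put $L'=(750/\eta)^{27/28}L$. By (B),
$$\rho(L')\ge e^{-p}\,2^{-27/28}>e^{-2p}.$$

Since $\rho(L')=\int\nu(y+L')\,d\nu(y)$, some $y$ has $\nu(y+L')>e^{-2p}$. By (9), the set $y+L'$ has $\mu$-measure at least $e^{-6p}$ and contains a point $x$ with $\theta\cdot x\ge m/2$. Finally, $y+L'\subset x+2L'$, and
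$$2L'\subset\frac{3000}{\eta}K+3000\,\eta^{1/28}Z=RK+\tfrac1{64}Z.\qquad∎$$

*Proof of Theorem 2.* Define
$$F(x)=-\log\mu(x+2RK),\qquad h=\sup_{x\in Z/8}F(x).$$
The function $F$ is convex, and $F(0)\le p$. Comparing support functions shows that $Z$ lies in the support of $\mu$. So the continuous function $x\mapsto\mu(x+2RK)$ is positive on $Z$, and $h<\infty$.

By convexity, $F\le(p+h)/2$ on $Z/16$. Choose a maximal set $S\subset Z/16$ for which the translates $s+2RK$ are disjoint. Then $|S|\le e^{(p+h)/2}$ and $Z/16\subset S+4RK$. Dividing by $4$,
$$Z/64\subset S/4+RK.$$

Fix $\theta\neq0$ and take $x$ from Lemma 6. The sets $x+s/4+2RK$, $s\in S$, cover $x+RK+Z/64$. So some point $z=x+s/4$ satisfies
$$F(z)\le6p+\frac{p+h}2,\qquad \theta\cdot z\ge\Big(\frac14-\frac1{64}\Big)h_Z(\theta)\ge\frac18h_Z(\theta).$$
This holds for every $\theta\ne0$. Hence the closed convex set $\{F\le(13p+h)/2\}$ contains $Z/8$. It follows that $h\le(13p+h)/2$, that is, $h\le13p$.

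A maximal disjoint family of translates of $2RK$ centred in $Z/8$ therefore has at most $e^{13p}$ members. The corresponding translates of $4RK$ cover $Z/8$. ∎

## 5. Proof of Theorem 1

Let $C_1=124(1+32R)$. Suppose first that $\mu$ and $K$ are as in Theorem 2, with $\mu(K)\ge e^{-q}$ and $q\ge1$. By Lemma 5 and Theorem 2, at most $e^{13q}$ translates of $C_1K$ carry mass at least $1-e^{-q}$. Discarding the translates of mass less than $e^{-14q}$ loses at most a further $e^{-q}$. Thus
$$\mu\{x:\mu(x+2C_1K)\ge e^{-14q}\}\ge1-2e^{-q}.\tag{10}$$

Now let $w,w'$ be independent with law $\Pi$, and let $\mu$ be the law of $w-w'$. It is symmetric and log-concave, and $\mu(B(0,2\varepsilon))\ge e^{-2p}$.

By separability and Hahn–Banach, $\|x\|=\sup_k|\ell_k(x)|$ for a sequence of continuous linear functionals. Put $\|x\|_m=\max_{k\le m}|\ell_k(x)|$. The image of $\mu$ under $(\ell_1,\dots,\ell_m)$ has a log-concave density on a linear subspace [3]. Apply (10) on that subspace with $q=2p$; the zero-dimensional case is trivial. We find that
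$$A_m=\big\{x:\ \mu\{y:\|y-x\|_m\le4C_1\varepsilon\}\ge e^{-28p}\big\}$$
has measure at least $1-2e^{-2p}\ge1-e^{-p}$. The sets $A_m$ decrease to
$$A=\{x:\mu(B(x,4C_1\varepsilon))\ge e^{-28p}\},$$
so $\mu(A)\ge1-e^{-p}$.

A subset of $A$ whose mutual distances exceed $8C_1\varepsilon$ has at most $e^{28p}$ points. So $A$ is covered by that many balls of radius $8C_1\varepsilon$. By Fubini's theorem, $\Pi(w'+A)\ge1-e^{-p}$ for some $w'$. This proves the theorem with $C_0=8C_1$. ∎

## 6. Posterior contraction

### Proof of Theorem 3

Write $B_r=B(w_0,r)$ and $\varphi(r)=-\log\Pi(B_r)$. By log-concavity and the hypotheses, $\varphi$ is finite, convex and nonincreasing on $(0,\infty)$. It tends to $0$ at infinity and is not identically zero.

Hence $(\varphi(r)-\varphi(2r))/r$ is continuous, nonincreasing and positive for small $r$. It equals $nr$ at exactly one point $\varepsilon=\varepsilon_n$, which is the solution of (2). Convexity also gives
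$$\varphi(r)-\varphi(2r)\ge n\varepsilon r\quad(r\le\varepsilon),\qquad \varphi(\varepsilon)-\varphi(t)\le n\varepsilon t\quad(t\ge2\varepsilon).\tag{11}$$

Let $\mathcal E=\int (f_w/f_{w_0})\,d\Pi(w)$ be the denominator in Bayes' formula. Apply Jensen's inequality to $\Pi(\cdot\mid B_r)$, and then (K) and Chebyshev's inequality. For all $r,u>0$ this gives
$$P_{w_0}\big(\mathcal E<\Pi(B_r)\,e^{-bnr^2-u}\big)\le bnr^2/u^2.\tag{12}$$

*Lower bound.* Let $\delta=\min(1,1/(16b))$. By (11),
$$\mathbb E_{w_0}\int_{B_{\delta\varepsilon}}\frac{f_w}{f_{w_0}}\,d\Pi\le\Pi(B_{\delta\varepsilon})\le e^{-\delta n\varepsilon^2}\Pi(B_{2\delta\varepsilon}).$$
Use (12) with $r=2\delta\varepsilon$ and $u=\delta n\varepsilon^2/4$. Since $bnr^2\le u$, we obtain
$$\mathbb E_{w_0}\Pi(B_{\delta\varepsilon}\mid X)\le e^{-\delta n\varepsilon^2/2}+\frac{64b}{n\varepsilon^2}\le\frac C{n\varepsilon^2}.$$

*Upper bound.* Put $\gamma=a/56$. Choose $M\ge1$ with
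$$2/M+b/M^2\le\gamma/4,\qquad 2C_0/M\le\xi.$$
Fix $s\ge M\varepsilon$, and set $p=\gamma ns^2$ and $S=\Theta\cap(B_{2s}\setminus B_s)$. Then
$$2n\varepsilon s+bn\varepsilon^2\le p/4.\tag{13}$$
We claim that $\mathbb E_{w_0}\Pi(S\mid X)\le7/p$. We may assume $p\ge1$.

The conditioned prior $\Pi(\cdot\mid B_{2s})$ is log-concave. By (11) and (13), it gives $B_\varepsilon$ mass at least $e^{-2n\varepsilon s}\ge e^{-p}$. Theorem 1 provides at most $e^{28p}$ balls of radius $C_0\varepsilon$ that cover $B_{2s}$, except for a set of prior mass at most $e^{-p}\Pi(B_{2s})$.

In each ball that meets $S$, choose a point $w_j\in S$. That ball lies in $B(w_j,\xi\|w_j-w_0\|)$. Let $\chi$ be the maximum of the tests given by (T) for the points $w_j$. Since $ans^2=56p$,
$$\mathbb E_{w_0}\chi\le e^{-28p},\qquad \mathbb E_{w_0}\Big[(1-\chi)\int_S\frac{f_w}{f_{w_0}}\,d\Pi\Big]\le2e^{-p}\,\Pi(B_{2s}).$$
Apply (12) with $r=\varepsilon$ and $u=p/4$, and then (11) and (13). This gives
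$$\mathbb E_{w_0}\Pi(S\mid X)\le e^{-28p}+\frac4p+2e^{-p/2}\le\frac7p.$$
Summing over $s=2^jr$, $j\ge0$, completes the proof. ∎

The proof applies Theorem 1 to the prior conditioned on a ball. So it uses non-Gaussian log-concave measures even when $\Pi$ is Gaussian.

### Proof of Corollary 4

Fix $\kappa\ge1$ and apply Theorem 1 with $p=\kappa n\bar\varepsilon_n^2$. We obtain closed sets $\mathcal B_n$ with
$$\log N(C_0\bar\varepsilon_n,\mathcal B_n,\|\cdot\|)\le28\kappa n\bar\varepsilon_n^2,\qquad \Pi(\mathcal B_n^c)\le e^{-\kappa n\bar\varepsilon_n^2},$$
where $N$ denotes the covering number. Together with (1), these are the three conclusions of [18, Theorem 2.1], up to constants.

In cases 1 and 2, Lemmas 3.1 and 3.2 of [18] apply. For $\|v-w\|\le1$, they bound the squared Hellinger distance, the Kullback–Leibler divergence and the second moment of the log-likelihood ratio by a multiple of $\|v-w\|^2$. The general contraction theorem [9, Theorem 8.9] then applies for $\kappa$ large enough.

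Case 3 follows from Theorem 3, because (1) implies $\varepsilon_n\le\bar\varepsilon_n$. (If $\varphi\equiv0$, there is nothing to prove.) ∎

### An example

Let $(\psi_{jk})$ be a continuous, compactly supported wavelet basis on $[0,1]$, and let $\alpha>0$. Consider the prior
$$w=\sum_{j,k}2^{-j(\alpha+1/2)}\zeta_{jk}\psi_{jk},$$
where the $\zeta_{jk}$ are i.i.d. with any positive log-concave density. Let $w_0$ have the same form with bounded coefficients $a_{jk}$. This holds for $w_0\in C^\alpha$ when the basis is regular enough.

Put $t_j=2^{\alpha(j-J)-\alpha|j-J|/2}$. On the event that $|\zeta_{jk}-a_{jk}|\le t_j$ for all $j,k$, we have $\|w-w_0\|_\infty\lesssim2^{-J\alpha}$. The negative log-probability of this event is at most a multiple of
$$\sum_{j\le J}2^j(1+J-j)+\sum_{j>J}2^je^{-ct_j}\lesssim2^J.$$
With $2^J\asymp n^{1/(2\alpha+1)}$, Corollary 4 gives the minimax Hellinger rate $n^{-\alpha/(2\alpha+1)}$ in density estimation, for every $\alpha>0$. This removes the loss in [1].

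## Appendix: proof of (B)

We follow the moment-map method of [15], specialized to dilations. No novelty is claimed here.

Approximate the potential of $\rho$ and the convex indicator function of $L$ by mollified Moreau envelopes, and add a small quadratic to the former. By dominated convergence, it suffices to show that $t\mapsto\log\int e^{-V(x)-G(e^tx)}dx$ is concave. Here $V,G$ are smooth, even and convex, with bounded Hessians, and $V''\ge\kappa I$ for some $\kappa>0$. By rescaling $G$, it suffices to treat $t=0$.

Normalize $\Phi=V+G$ so that $\nu=e^{-\Phi}dx$ is a probability measure, with expectation $\mathbb E$. Differentiating twice, we must prove
$$\operatorname{Var}f\le\mathbb Ef+\mathbb E\,G''(x,x),\qquad f=x\cdot\nabla G.\tag{A1}$$

**Step 1: the moment map.** There is a smooth convex $\psi$ with $0<\psi''\le(4/\kappa)I$ such that $\nabla\psi$ is a diffeomorphism of $\mathbb R^d$ pushing $e^{-\psi}dz$ to $\nu$.

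To see this, condition $\nu$ on the centred ball of radius $k$. The conditioned measure has a smooth even moment potential $\psi_k$ with $\psi_k''\le(4/\kappa)I$; see [7] and [17, Proposition 3.1 and Remark 3.5]. Put $g=e^{-\psi_k}$. For a unit vector $\theta$ and $y\perp\theta$, let $t_y$ maximize $g(y+t\theta)$. Log-concavity gives
$$g\big((y+t_y\theta+t\theta)/2\big)\ge g(y+t_y\theta)\sqrt{g(t\theta)/g(0)}.$$
Integrating over $y$ and $t$, as in [17, Lemma 2.3], gives
$$2^d\ge\tfrac12\int|\partial_\theta g|\,dz\cdot\int\sqrt{g(t\theta)/g(0)}\,dt.$$
The first integral is the mean of $|\theta\cdot x|$ under the conditioned measure, so it is bounded below uniformly in $k\geq1$ and $\theta$. Hence, uniformly in $k$,
$$c|z|-C\le\psi_k(z)-\psi_k(0)\le2|z|^2/\kappa.$$
Normalization then bounds $\psi_k(0)$. A subsequence converges in $C^1_{\rm loc}$ to a function $\psi$ with the required push-forward property. Caffarelli's regularity theorem on the whole space [6] and bootstrapping give the remaining assertions.

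**Step 2: identities.** Define $\tau(x)=\psi''((\nabla\psi)^{-1}(x))$. We sum over repeated indices. The tensor $\Gamma_{abi}=\tau_{ac}\partial_c\tau_{bi}$ is the third derivative of $\psi$, so it is symmetric.

Put $\delta_b=\partial_b-\Phi_b$. Then $-\delta_b$ is the adjoint of $\partial_b$ in $L_2(\nu)$, and $\partial_a\delta_b=\delta_b\partial_a-\Phi_{ab}$. Differentiating $\log\det\psi''=\Phi(\nabla\psi)-\psi$ gives
$$\delta_b\tau_{bi}=-x_i.\tag{A2}$$
Let $\mathcal Au=-\delta_i(\tau_{ij}\partial_ju)=x\cdot\nabla u-\operatorname{tr}(\tau u'')$. For $u\in C_c^\infty$, set
$$U=u'',\qquad Q=\tau U\tau,\qquad v_i=-\delta_bQ_{ib},\qquad F_u=-\delta_iv_i.$$
Expanding with (A2) and the symmetry of $\Gamma$ gives $v=\tau\nabla(\mathcal A-1)u$. Hence $F_u=\mathcal A(\mathcal A-1)u$, and the matrix $(Dv)\tau$ is symmetric.

**Step 3: a tensor inequality.** Put
$$\alpha=\mathbb E\,\partial_av_i(\tau U)_{ai},\qquad\beta=\mathbb E\operatorname{tr}(\tau U\tau U),\qquad\gamma=\mathbb E\operatorname{tr}(\Phi''Q\tau^{-1}Q).$$
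Differentiate the definition of $v$, multiply by $\tau U$ and integrate by parts. Do the same with (A2) and $\tau U\tau U$. The results are
$$\alpha-\gamma=\mathbb E\,\partial_aQ_{ib}\,\partial_b(\tau U)_{ai},\qquad \beta-\gamma=\mathbb E\,\partial_a\tau_{bi}\,\partial_b(\tau U\tau U)_{ai}.$$

The integrands are invariant under linear changes of coordinates. At a given point we may therefore assume $\tau=I$ and $U=\operatorname{diag}(\lambda_i)$. Write $P=u_{abi}$ and $\Gamma=\Gamma_{abi}$. Twice the first integrand minus the second equals
$$\sum_{a,b,i}(P+\Gamma\lambda_i)\big(2P+\Gamma(2\lambda_b+\lambda_i-\lambda_a)\big).$$
After averaging over permutations of $(a,b,i)$, the summand becomes
$$2\Big(P+\Gamma\,\frac{\lambda_a+\lambda_b+\lambda_i}3\Big)^2+\frac{\Gamma^2}{18}\big[(\lambda_a-\lambda_b)^2+(\lambda_b-\lambda_i)^2+(\lambda_i-\lambda_a)^2\big]\ge0.$$
Thus $2\alpha-\beta\ge\gamma$.

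In the same coordinates $Dv$ is symmetric, so $\operatorname{tr}((Dv-U)^2)\ge0$. This gives $\mathbb E\operatorname{tr}((Dv)^2)\ge2\alpha-\beta\ge\gamma$. Integrating by parts twice and using $\Phi''\ge G''$, we obtain
$$\mathbb EF_u^2=\mathbb E\operatorname{tr}((Dv)^2)+\mathbb E\,\Phi''(v,v)\ge\mathbb E\operatorname{tr}(G''Q\tau^{-1}Q)+\mathbb E\,G''(v,v).$$
Integration by parts also gives
$$\mathbb EfF_u=\mathbb E\,\nabla f\cdot v=\mathbb E\operatorname{tr}(G''Q)+\mathbb E\,G''(x,v).$$
We have $2Q\le\tau+Q\tau^{-1}Q$ and $2G''(x,v)\le G''(x,x)+G''(v,v)$. Also, $\mathbb E\operatorname{tr}(G''\tau)=\mathbb Ef$ by (A2). Therefore
$$2\,\mathbb EfF_u-\mathbb EF_u^2\le\mathbb Ef+\mathbb E\,G''(x,x).\tag{A3}$$

**Step 4: density.** The operator $\mathcal A$ is the nonnegative weighted Laplacian of the metric $\tau^{-1}$. This metric is complete because $\tau$ is bounded. By Chernoff's theorem [5], all powers of $\mathcal A$ are essentially self-adjoint on $C_c^\infty$.

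Suppose $g\in L_2(\nu)$ is orthogonal to every $F_u$. Then $g$ lies in the kernel of the self-adjoint operator $\mathcal A(\mathcal A-1)$. Choose $u_k\in C_c^\infty$ converging to $g$ in the graph norm of $\mathcal A^2$. Then
$$\mathbb E\operatorname{tr}(\tau u_k''\tau u_k'')=\mathbb E\,u_kF_{u_k}\to0.$$
So $g''=0$ as a distribution, and $g$ is affine.

The function $f-\mathbb Ef$ is even with mean zero, so it is orthogonal to all affine functions. It is therefore an $L_2(\nu)$-limit of functions $F_u$. Passing to the limit in (A3) proves (A1). ∎
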